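\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}

\title{Volume bounds of Dehn fillings and conic 4-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a hyperbolic manifold of finite volume and dimension at least $4$, with torus cusps. We prove that on every sufficiently long Dehn filling of $M$, a metric with sectional curvature between $-1$ and $1$ has larger volume than $M$, and that this bound is optimal. This computes Gromov's minimal volume of these closed aspherical manifolds. The infimum is never attained, and all minimizing sequences converge to $M$. Cone singularities along the cores are allowed. In particular, certain conic $4$-spheres and homology $4$-spheres have minimal volume exactly $8\pi^2/3$.
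\end{abstract}

\maketitle

\section{Introduction}
This paper determines how small the volume of a long Dehn filling can be, in dimension $n\geq4$, when its sectional curvature is bounded.

We begin with notation. Let $(M,g_0)$ be a connected, oriented, complete, noncompact hyperbolic $n$-manifold of finite volume $V$. We assume, as can be arranged in a finite cover, that its ends are disjoint cusps
\[
(\R^{n-1}/\Lambda_j)\times[0,\infty),\qquad g_0=dt^2+e^{-2t}|dx|^2,
\]
where the $\Lambda_j$ are lattices. Set $t=0$ outside the cusps and $M_T=\{t\leq T\}$.

Choose nonzero vectors $\sigma_j\in\Lambda_j$, and write $\sigma_j=k_j\sigma_j'$ with $\sigma_j'$ primitive and $k_j\geq1$. The \emph{Dehn filling} $M(\sigma)$ is obtained by attaching a copy of $D^2\times \mathbb T^{n-2}$ to each boundary torus of $M_0$, by an affine map sending $\partial D^2$ to $\sigma_j'$. A metric on $M(\sigma)$ is required to have cone angle $2\pi/k_j$ along the core $\{0\}\times \mathbb T^{n-2}$. This means that it is locally the quotient of a smooth metric by the rotation of order $k_j$. If all $\sigma_j$ are primitive, these are just the smooth metrics on a closed manifold. We put $|\sigma|=\min_j|\sigma_j|$.

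The known geometry of fillings with $|\sigma|$ large depends on the dimension.
\begin{description}
\item[Dimension $3$] $M(\sigma)$ is hyperbolic, of volume strictly less than $V$ (Thurston \cite{Th}).
\item[Dimension $n\geq4$] $M(\sigma)$ is not hyperbolic, but it has a metric of nonpositive curvature \cite{Sc,FM1}. For primitive $\sigma$ it has an Einstein metric \cite{An,Bam}, and its simplicial volume is positive \cite{FM2}.
\end{description}

From now on $n\geq 4$. Our main result says that the loss of volume found by Thurston cannot occur in these dimensions, even if the curvature is allowed to vary.

\begin{thm}[Main theorem]\label{T1}
For every $b>0$ there is $L=L(M,b)$ with the following property. If $|\sigma|\geq L$, then every metric $g$ on $M(\sigma)$ with sectional curvature $-1\leq K_g\leq b$ satisfies
\[
\Vol(M(\sigma),g)>\Vol(M,g_0).
\]
\end{thm}

The extremal model for this bound is the cusped manifold itself. It minimizes volume strictly among all complete manifolds that resemble it on a large compact set, whatever their topology elsewhere.

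\begin{thm}\label{T2}
For every $b>0$ there are $\delta=\delta(n,b)>0$ and $T_0=T_0(M,b)$ with the following property. Let $(N,g)$ be a connected complete Riemannian $n$-manifold with $-1\leq K_g\leq b$. Suppose that some embedding $\varphi:M_{T_0}\to N$ satisfies $|\varphi^*g-g_0|\leq\delta$. Then $\Vol(N,g)\geq V$, with equality if and only if $(N,g)$ is isometric to $(M,g_0)$.
\end{thm}

The same model is the limit of all metrics whose volumes approach the bound.

\begin{thm}\label{T3}
Let $|\sigma|\geq L$, and let $g_l$ be metrics on $M(\sigma)$ with $-1\leq K_{g_l}\leq b$ and $\Vol(M(\sigma),g_l)\to V$. Then, for suitable base points, $(M(\sigma),g_l)$ converges to $(M,g_0)$ in the pointed $C^1$ sense, and hence in the pointed Gromov--Hausdorff sense.
\end{thm}

These results are aimed at Gromov's minimal volume \cite{G},
\[
\MinVol(Y)=\inf\{\Vol(Y,g): g\text{ complete},\ |K_g|\leq1\}.
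\]
Few nonzero values of this invariant are known. For closed surfaces it is given by the Gauss--Bonnet formula. Fang and Lai \cite{FL} extended the definition to conic surfaces and computed it for conic $2$-spheres with angles less than $2\pi$. Their paper, which also points out the difficulty of computing minimal volumes in general, is our starting point. Besson, Courtois and Gallot \cite{BCG2} proved that on a closed hyperbolic manifold the hyperbolic metric attains the infimum. This was extended to finite volume in \cite{BCS,St}, and to manifolds glued from cusped hyperbolic pieces and collapsible pieces along incompressible boundaries in \cite{CS}. To our knowledge, all nonzero values found so far in dimension $n\geq4$ are of this kind, with a lower bound that comes from the barycenter method alone. For the spheres of even dimension $n\geq 4$, it is an old question whether the round metric is minimal; see \cite[Chapter 11]{Ber}.

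For long fillings we obtain the exact value. In the conic case the infimum is over metrics with the prescribed cone angles, as in \cite{FL}.

\begin{thm}\label{T4}
If $|\sigma|\geq L(M,b)$, the infimum of the volumes of metrics on $M(\sigma)$ with $-1\leq K\leq b$ is $V$. In particular, for $|\sigma|\geq L(M,1)$,
\[
\MinVol(M(\sigma))=\Vol(M,g_0),
\]
and no metric attains this value. For even $n$ it equals $\frac12|\chi(M(\sigma))|\Vol(S^n)$.
\end{thm}

\begin{rem}
Theorems \ref{T1} and \ref{T2} are false for $n=3$, by Thurston's theorem. For $n=4$, Theorem \ref{T1} is also false if $K\geq-1$ is weakened to $\Ric\geq-3g$. Indeed, Anderson's Einstein metrics with $\Ric=-3g$ have uniformly bounded curvature and volume less than $V$ \cite{An}. So no argument that uses only the Ricci curvature or the volume entropy can give Theorem \ref{T4}.
\end{rem}

Ivan\v si\'c \cite{I1,I2} found five disjoint tori $\Sigma_1,\dots,\Sigma_5$ in $S^4$ whose complement is hyperbolic of finite volume. Ratcliffe and Tschantz \cite{RT} found arbitrarily long primitive fillings of this complement that are aspherical integral homology spheres. We write $(S^4,D)$, where $D=\sum_j(\frac1{k_j}-1)\Sigma_j$, for the sphere with cone angle $2\pi/k_j$ along $\Sigma_j$.

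\begin{cor}\label{C1}
If all $k_j$ are sufficiently large, then
\[
\MinVol(S^4,D)=\frac{8\pi^2}{3},
\]
which is the volume of the unit round $4$-sphere. The homology $4$-spheres of Ratcliffe and Tschantz with $|\sigma|$ sufficiently large also have minimal volume $8\pi^2/3$.
\end{cor}

\begin{rem}
Our constant $L$ comes from compactness arguments, and we do not decide the case $k_j=1$ of the smooth $4$-sphere. The construction in Section 3 does apply to it. So if the round metric is minimal, then $S^4$ also has a minimizing sequence that converges to a hyperbolic link complement.
\end{rem}

The proof has a global part and a local part. The global part follows \cite{BCG2}, combined with Cheeger--Gromov convergence in the manner of Bessi\`eres \cite{Bes}; Song \cite{So} has used barycenter maps on fillings to study their spherical volume. It shows that a metric of volume at most $V$ is nearly hyperbolic on a large piece $M_{T}$. This gives the lower bound only up to an error, and the local part removes the error. In a harmonic gauge, the volume excess controls the integral of ${\rm Scal}+n(n-1)$ over $M_T$, up to a multiple of the area of $\partial M_T$. This is a version with boundary of the local volume comparison in \cite{BCG1}. On the other hand, if $K\geq-1$ and $n\geq4$, any deviation from a hyperbolic cusp at depth $T$ forces an excess of curvature that decays towards the thick part no faster than $e^{2(t-T)}$. The cross sections grow like $e^{(n-1)(T-t)}$, so the two facts together exclude a deviation. The nearly hyperbolic piece can then be prolonged indefinitely, which is impossible in a closed manifold.

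Section 2 contains the proof of Theorem \ref{T1}. The remaining statements are proved in Section 3.

\section{Proof of the main theorem}
Throughout, $(N,g)$ is a connected complete $n$-manifold with $-1\leq K_g\leq b$. It may have cone angles $2\pi/k$, in the sense above, along disjoint submanifolds of codimension two. Put
\[
q={\rm Scal}_g+n(n-1).
\]
The tensor $\Ric_g+(n-1)g$ is nonnegative with trace $q$, so its norm is at most $q$.

Tensors on $M$ are measured with $g_0$, whose connection and volume form are $\nabla$ and $dv_0$. H\"older and Sobolev norms are uniformly local: we lift to $\HH^n$ and take the supremum of the norms on unit balls, intersected with the domain. We fix $p=2n$.

A \emph{$\delta$-chart of depth $T$} is a bi-Lipschitz embedding $\varphi$ of $M_T$ into the smooth part of $N$ such that $|\varphi^*g-g_0|\leq\delta$ almost everywhere. We always take $T\geq3$, and write
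\[
\rho=\delta^{2/3}.
\]
The point of this choice is that $\rho^2\ll\delta\ll\rho$. Positive constants $c,C$ depend only on $n$ and $b$, while $C'$ may also depend on $M$ and $\delta$. No constant depends on $N$ or $T$.

\subsection{Harmonic gauge}

\begin{lem}\label{gauge}
Let $\varepsilon>0$, and let $\delta$ be small in terms of $n,b,\varepsilon$. If $N$ has a $\delta$-chart of depth $T$, there is a smooth embedding $\psi$ of $M_{T-2\rho}$ into the smooth part of $N$ such that $\psi^{-1}$ is harmonic and $h=\psi^*g-g_0$ satisfies
\begin{equation}\label{hbounds}
|h|\leq\varepsilon,\qquad \|h\|_{L^p}\leq C\delta,\qquad \|h\|_{W^{2,p}}+\|h\|_{C^{1,1/2}}\leq C'.
\end{equation}
\end{lem}

\begin{proof}
Extend $\varphi^*g-g_0$ by zero to $M$, and let $h_0$ be its lift to $\HH^n$. For a vector field $X$ put $u(y)=\exp_yX(y)$. The weak harmonic map equation for $u:(\HH^n,g_0+h_0)\to(\HH^n,g_0)$ has the form
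\[
P(h_0,X):=\nabla^*\big(P_1(h_0,X,\nabla X)\big)+P_2(h_0,X,\nabla X)=0,
\]
where $P_i$ is a polynomial of degree $i$ in $\nabla X$ with coefficients smooth in $(h_0,X)$. Since $p>n$, $P$ is a smooth map from a neighborhood of the origin in $L^\infty\times W^{1,p}$ to $W^{-1,p}$. It vanishes at the origin, where its derivative in $X$ is the Jacobi operator $\nabla^*\nabla+n-1$.

This operator is an isomorphism from $W^{1,p}$ to $W^{-1,p}$. Indeed, by Kato's inequality, $\Delta|X|\geq(n-1)|X|$ wherever $X$ solves the homogeneous equation. So there is no bounded kernel. Also, the $L^2$ solution for a right side supported in a unit ball is dominated, away from that ball, by the Green function of $-\Delta+n-1$. This function is integrable on $\HH^n$, so a partition of unity and interior $L^p$ estimates give a bounded inverse.

The implicit function theorem now gives a solution with $\|X\|_{W^{1,p}}\leq C\delta$. It is $\pi_1(M)$-invariant by uniqueness, and $u$ moves points by at most $C\delta$.

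Over the interior of $M_T$, the metric $g_0+h_0$ is locally isometric to $N$. In the smooth structure coming from $N$, the map $u$ is continuous and weakly harmonic, hence smooth. Take a point $y$ over $M_{T-\rho}$ and multiply all lengths by $\rho^{-1}$. The ball of radius $1/2$ about $y$ then has small curvature and almost Euclidean volume. By \cite{CGT,JK}, a ball of definite radius about $y$ has harmonic coordinates in which the metric is bounded in $W^{2,p}$. Cheng's gradient estimate \cite{Ch} and elliptic regularity bound $u$ in $W^{3,p}$ on a smaller ball.

Along any sequence with $\delta\to0$, the rescaled source and target become Euclidean. The identity map between them is locally $(1+\delta)$-bi-Lipschitz, and $u$ differs from it by at most $C\delta/\rho\to0$. So a subsequence of the maps $u$ converges to a Euclidean isometry, uniformly and hence in $C^2$.

It follows that for small $\delta$, in the original scale, $u$ is an almost isometric embedding on the ball of radius $c\rho$ about each such $y$. Since $C\delta\ll c\rho$, it is injective over $M_{T-\rho}$, and its image contains the preimage of $M_{T-2\rho}$. Put $\psi=\varphi\circ u^{-1}$. The first and third bounds in (\ref{hbounds}) have just been proved. The second follows from $u^*(g_0+h)=g_0+h_0$, which gives $|h|\circ u\leq C(|h_0|+|X|+|\nabla X|)$.
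\end{proof}

\subsection{Volume controls the curvature excess}

\begin{lem}\label{volume}
If $\varepsilon$ is small in terms of $n$, the embedding of Lemma \ref{gauge} satisfies
\begin{equation}\label{vol}
c\int_{M_{T-2}}\big(q+|h|^2+|\nabla h|^2\big)\,dv_0\leq\Vol(N,g)-V+C'e^{-(n-1)T}.
\end{equation}
\end{lem}

\begin{proof}
Write $g$ for $g_0+h$. Since the identity from $g$ to $g_0$ is harmonic, the Ricci--DeTurck formula \cite[Lemma 2.1]{Sh} with hyperbolic background gives
\begin{equation}\label{ricci}
2\big(\Ric_g+(n-1)g\big)=-g^{ij}\nabla_i\nabla_jh-2h+2(\tr h)g_0+O(|h|^2+|\nabla h|^2),
\end{equation}
with a constant depending only on $n$.

We also use Koiso's identity \cite{K}. For a compactly supported symmetric tensor $w$, commuting derivatives gives
\[
\int|\nabla w|^2\geq\int\nabla_iw_{jk}\nabla_jw_{ik}=\int|{\rm div}\,w|^2+n|w|^2-(\tr w)^2.
\]
Applying this to three quarters of the gradient term yields
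\begin{equation}\label{koiso}
\int|\nabla w|^2-2|w|^2+2(\tr w)^2\geq\frac14\int|\nabla w|^2+|w|^2.
\end{equation}

Let $\phi(t)$ be a standard cutoff, equal to $1$ on $M_{T-2}$ and to $0$ outside $M_{T-1}$. Put
\[
Q=\int\phi^2q\,dv_0,\qquad I=\int\phi^2(|h|^2+|\nabla h|^2)\,dv_0,\qquad A=e^{-(n-1)T}.
\]
By (\ref{hbounds}), every term below that contains $\nabla\phi$ is bounded by $C'A$. Pair (\ref{ricci}) with $\phi^2h$, integrate by parts, and use (\ref{koiso}) with $w=\phi h$. This gives $I\leq C\varepsilon(Q+I)+C'A$, so
\begin{equation}\label{IQ}
I\leq C\varepsilon Q+C'A.
\end{equation}
Next take the $g$-trace of (\ref{ricci}), multiply by $\phi^2$ and integrate by parts. We obtain
\[
Q\leq(n-1)\int\phi^2\tr h\,dv_0+CI+C'A.
\]
Finally, $dv_g=(1+\frac12\tr h+O(|h|^2))\,dv_0$, and $\psi$ is injective. Hence
\[
\Vol(N,g)\geq\int\phi^2dv_g\geq V+\frac{Q}{2(n-1)}-CI-C'A.
\]
The constants $C$ in this proof depend only on $n$. For small $\varepsilon$, the last inequality and (\ref{IQ}) give (\ref{vol}).
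\end{proof}

We fix $\varepsilon$ accordingly.

\subsection{Rigidity of invariant cusps}
The next lemma is the step that fails in dimension three. It is an analogue for cusps of the gap theorems of Greene and Wu \cite{GW}.

\begin{lem}\label{ode}
Let $\hat g=g_0+\hat h$ be a metric of class $W^{2,p}_{\rm loc}$ on $\R^{n-1}\times(-\infty,t_*)$, invariant under the translations of $\R^{n-1}$, with $K_{\hat g}\geq-1$ almost everywhere. Put $\hat q={\rm Scal}_{\hat g}+n(n-1)$. Suppose that near $t=-\infty$, for some $\gamma>0$,
\begin{equation}\label{finite}
|\hat h|+|\nabla\hat h|=O(e^{\gamma t}),\qquad\int_{-\infty}\hat q\,e^{-(n-1)t}\,dt<\infty.
\end{equation}
Then $\hat g=\Theta^*g_0$ for a $C^2$ map $\Theta(x,t)=(x+\xi(t),\,t+\zeta(t))$ with $1+\zeta'>0$ and
\begin{equation}\label{theta}
e^{-t}(|\xi|+|\xi'|)+|\zeta|+|\zeta'|=O(e^{\gamma t}).
\end{equation}
\end{lem}

\begin{proof}
Completing the square, write
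\[
\hat g=(1+\zeta')^2dt^2+G_{ij}\,(dx^i+\xi_i'\,dt)(dx^j+\xi_j'\,dt),
\]
where all coefficients depend only on $t$. Integrating from $-\infty$ defines $\xi$ and $\zeta$ of class $W^{3,p}_{\rm loc}$ satisfying (\ref{theta}). In the coordinates $x+\xi$ and $\tau=t+\zeta$ we have $\hat g=d\tau^2+G(\tau)$, and $e^{2\tau}G\to {\rm Id}$ as $\tau\to-\infty$. So it is enough to show that the shape operator $U=-\frac12G^{-1}\partial_\tau G$ is the identity.

Let $1+a_1,\dots,1+a_{n-1}$ be the eigenvalues of $U$, and put $m=-\sum a_i$. Then $a\to0$ as $\tau\to-\infty$. The levels are flat, so the Gauss equation and $K\geq-1$ give
\[
d_{ij}:=1-(1+a_i)(1+a_j)\geq0\quad(i\neq j),\qquad \hat q\geq2d,\quad\text{where }d=\sum_{i<j}d_{ij}.
\]
Since $n\geq4$, each index $i$ belongs to a triple $i,j,k$ of distinct indices, and
\[
2a_i=d_{jk}-d_{ij}-d_{ik}+O(|a|^2).
\]
Thus $|a|\leq Cd+C|a|^2$. Also $d=(n-2)m+O(|a|^2)$. It follows that wherever $|a|$ is small,
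\begin{equation}\label{compare}
m\geq c|a|,\qquad\hat q\geq cm.
\end{equation}
The traced Riccati equation $\partial_\tau\tr U=|U|^2+\Ric(\partial_\tau,\partial_\tau)$ gives, almost everywhere,
\begin{equation}\label{riccati}
\partial_\tau m\leq(n-1)-\sum(1+a_i)^2\leq2m.
\end{equation}

Suppose that $m(\tau_0)>0$ for some $\tau_0$. By (\ref{riccati}), $m(\tau)\geq m(\tau_0)e^{2(\tau-\tau_0)}$ for $\tau\leq\tau_0$. By (\ref{compare}), the integral in (\ref{finite}) is then at least a positive multiple of $\int_{-\infty}e^{(3-n)\tau}d\tau=\infty$. This contradiction shows that $m\leq0$ everywhere. By (\ref{compare}), $a=0$ wherever $|a|$ is small. Since $|a|$ is continuous and tends to $0$ at $-\infty$, it vanishes identically.
\end{proof}

\subsection{Prolonging a chart}

\begin{prop}\label{extend}
There are $\delta=\delta(n,b)>0$ and $T_0=T_0(M,b)$ with the following property. If $N$ has a $\delta$-chart of depth $T\geq T_0$ and
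\[
\Vol(N,g)\leq V+e^{-(n-1)T},
\]
then $N$ has a $\delta$-chart of depth $T+\rho$.
\end{prop}

\begin{proof}
Fix $\delta$ small in terms of $n$ and $b$. Let $N_l$ satisfy the hypotheses with depths $T_l\to\infty$. It is enough to construct the longer chart for infinitely many $l$. Let $\psi_l$ and $h_l$ be given by Lemma \ref{gauge}.

\emph{Step 1: the limit at the end of the chart.} By Lemma \ref{volume},
\begin{equation}\label{small}
\int_{M_{T_l-2}}(q_l+|h_l|^2)\,dv_0\leq C'e^{-(n-1)T_l}.
\end{equation}
A unit ball of $\HH^n$ centered at depth $t$ maps to $M$ with multiplicity at most $C'e^{(n-1)t}$. So the integral of $|h_l|^2$ over it is at most $C'e^{(n-1)(t-T_l)}$ when $t\leq T_l-3$. Interpolation with the $C^{1,1/2}$ bound gives $\gamma=\gamma(n)>0$ such that
\begin{equation}\label{decay}
|h_l|+|\nabla h_l|\leq C'e^{\gamma(t-T_l)}\quad\text{on }M_{T_l-2\rho}.
\end{equation}

In each cusp, use $(e^{-T_l}x,\,t-T_l)$ as new coordinates, again written $(x,t)$. The formula for $g_0$ is unchanged, and the lattice becomes $e^{-T_l}\Lambda_j$. After passing to a subsequence, $h_l$ converges on $\{t<-2\rho\}$, in $C^1_{\rm loc}$ and weakly in $W^{2,p}_{\rm loc}$, to a tensor $\hat h$. The lattices become dense, so $\hat h$ is translation invariant.

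The curvature tensors converge weakly in $L^p_{\rm loc}$, so $\hat g=g_0+\hat h$ has $K\geq-1$ almost everywhere. The averages $\bar q_l(t)\geq0$ of $q_l$ over the level tori converge weakly to $\hat q$, and (\ref{small}) gives
\[
\int_{-T_l}^{-2}\bar q_l\,e^{-(n-1)t}\,dt\leq C'.
\]
Together with (\ref{decay}), this yields (\ref{finite}). Hence $\hat g=\Theta^*g_0$, with $\Theta$ as in Lemma \ref{ode}.

\emph{Step 2: improving the chart.} The $L^p$ bound in (\ref{hbounds}) passes to $\hat h$. So there is $t_1\in(-4\rho,-3\rho)$ with
\[
|\hat h(t_1)|\leq C\delta\rho^{-1/p}\leq\rho.
\]
Restricting $\hat g=\Theta^*g_0$ to this level gives $|e^{-2\zeta(t_1)}-1|\leq\rho$. Therefore $t_1+\zeta(t_1)>-5\rho$, and $\Theta(\{t<t_1\})$ contains $\{t\leq-5\rho\}$.

Multiply $\xi$ and $\zeta$ by a cutoff equal to $0$ for $t\leq-R-1$ and to $1$ for $t\geq-R$. For large $R$ the resulting map $\Theta_R$ is an embedding, by (\ref{theta}). It commutes with translations, so it descends to the cusp. Do this in every cusp, extend by the identity, and put
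\[
\varphi_l=\psi_l\circ\Theta_R^{-1}:M_{T_l-5\rho}\to N_l.
\]
On the part corresponding to $t\leq-R$, and outside the cusps, (\ref{theta}) and (\ref{decay}) give $|\varphi_l^*g_l-g_0|=O(e^{-\gamma R})$, uniformly in $l$. On the remaining part this tensor is $\Theta_*(h_l-\hat h)$, which tends uniformly to zero. The boundary of the image is a union of smooth tori $\psi_l(\{t={\rm const}\})$, and their shape operators tend to the identity by $C^1$ convergence. Choose first $R$ and then $l$ large. Then
\begin{equation}\label{better}
|\varphi_l^*g_l-g_0|\leq\rho^2,\qquad|\nabla\nu+{\rm Id}|\leq\rho^2\ \text{ on }T\partial W.
\end{equation}
Here $W$ is the closure of the complement of the image of $\varphi_l$, $\nu$ is the unit normal pointing into $W$, and $\nabla\nu$ is computed with $g_l$.

\emph{Step 3: adding a collar.} Let $E(y,s)=\exp_y(s\nu)$ for $y\in\partial W$ and $0\leq s\leq7\rho$. By (\ref{better}) and the curvature bound, the Jacobi field $J$ determined by a unit vector $e\in T_y\partial W$ satisfies, in a parallel frame,
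\begin{equation}\label{jacobi}
J(s)=e^{-s}e+O(\rho^2),\qquad J'(s)=-e+O(\rho),
\end{equation}
with constants depending only on $n,b$. So $E$ is an immersion. On each local sheet, $s$ is a smooth function whose Hessian is negative definite on $\ker ds$. The same holds in a local branched cover if the geodesic reaches the singular set.

We claim that $E$ embeds $\partial W\times[0,6\rho]$ in the smooth part of $W$. Otherwise let $r\in(0,6\rho]$ be the first time at which this fails.

Suppose that $E(y,r)$ is singular. In the branched cover, the singular set is totally geodesic of dimension $n-2\geq2$. So it contains a geodesic through this point tangent to $\ker ds$. Nearby points of this geodesic have $s<r$, which means that the singular set was reached earlier.

Otherwise $E(y,r)=E(y',r')$ with $(y',r')\neq(y,r)$ and $r'\leq r$. If $r'<r$, the points $E(y,s)$ with $s$ slightly less than $r$ already have two preimages. If $r'=r$, the two sheets give functions $s_1,s_2$ near the common point. On a short geodesic leaving it in a direction of $\ker ds_1\cap\ker ds_2$, both functions are less than $r$. So again injectivity failed earlier. This proves the claim.

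Returning to the original coordinates, extend $\varphi_l$ by
\[
\varphi_l(x,T_l-5\rho+s)=E\big(\varphi_l(x,T_l-5\rho),s\big),\qquad0\leq s\leq6\rho.
\]
This is a bi-Lipschitz embedding of $M_{T_l+\rho}$. By (\ref{better}), (\ref{jacobi}) and the Gauss lemma,
\[
|\varphi_l^*g_l-g_0|\leq C\rho^2=C\delta^{4/3}\leq\delta.\qedhere
\]
\end{proof}

\subsection{Finding the first chart}
We now fix $\delta$ and $T_0$ as in Proposition \ref{extend}. The comparison metric on $M(\sigma)$ comes from the $2\pi$ construction of Gromov and Thurston, as extended in \cite{Sc,An,FM1}. We recall it in a form that includes the conic case.

\begin{lem}\label{npc}
For large $|\sigma|$, the filling $M(\sigma)$ has a metric $\bar g$ of nonpositive curvature that contains $M_S$ isometrically, where $S=\log(|\sigma|/2\pi)-2$.
\end{lem}

\begin{proof}
Choose smooth convex nondecreasing functions $f,w$ on $[0,\infty)$ with $f=r$ and $w=1$ near $0$, and $f=w=e^r$ for $r\geq2$. The metric $dr^2+f^2d\theta^2+w^2|dz|^2$ on $\R^2\times\R^{n-2}$ has diagonal curvature operator, with the nonpositive entries $-f''/f$, $-w''/w$, $-f'w'/(fw)$ and $-(w'/w)^2$. Identify the cylinder of $(\theta,z)$ with $\R^{n-1}/\Z\sigma_j$, scaled by $2\pi/|\sigma_j|$. Then $\Lambda_j/\Z\sigma_j$ acts isometrically, and the quotient has cone angle $2\pi/k_j$ along $r=0$. For $r\geq2$ its metric is that of the $j$-th cusp, with $t=\log(|\sigma_j|/2\pi)-r$.
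\end{proof}

\begin{prop}\label{first}
There are $L$ and $v_0>0$, depending on $M$ and $b$, with the following property. If $|\sigma|\geq L$ and $g$ is a metric on $M(\sigma)$ with $-1\leq K_g\leq b$ and volume at most $V+v_0$, then $(M(\sigma),g)$ has a $\delta$-chart of depth $T_0$.
\end{prop}

\begin{proof}
Let $Y_l=M(\sigma^l)$ with $|\sigma^l|\to\infty$, and let $g_l$ satisfy the curvature bounds and $\Vol(Y_l,g_l)\leq V+o(1)$. It suffices to show that a subsequence converges to $(M,g_0)$ in the pointed $C^1$ sense. We often omit the index $l$.

\emph{Step 1: the barycenter map.} By Lemma \ref{npc} and the Cartan--Hadamard theorem for orbifolds \cite[III.$\mathcal G$.2]{BH}, $Y=\tilde Y/\Gamma$, where $(\tilde Y,\bar g)$ is a Hadamard manifold. Let $d$ and $\bar d$ be the distances of $g$ and $\bar g$ on $\tilde Y$. Take $\kappa=\kappa_l>n-1$ with $\kappa_l\to n-1$. By Bishop's inequality we can normalize $e^{-\kappa d(x,z)}dv_g(z)$ to a probability measure $\mu_x$, and this measure has finite first moment.

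The functions $B_z=\log\cosh\bar d(\cdot,z)$ are smooth, proper and $1$-Lipschitz, with positive definite Hessian. Let $F(x)$ be the unique minimum point of $\int B_z\,d\mu_x(z)$. For almost every $z$, the function $d(\cdot,z)$ is smooth near a given point. So $F$ is $C^1$, by dominated convergence and the implicit function theorem. It is $\Gamma$-equivariant. Hence it descends to a map $F:(Y,g)\to(Y,\bar g)$, homotopic to the identity, which sends singular points to singular points.

Define symmetric forms at $F(x)$, $F(x)$ and $x$ respectively by
\[
\mathcal A=\int\Hess B_z\,d\mu_x,\quad H=\int (\nabla B_z)^{\otimes2}\,d\mu_x,\quad H'=\int(\nabla_xd(x,z))^{\otimes2}\,d\mu_x.
\]
Then $\tr H<1$ and $\tr H'=1$. Differentiating the equation for $F(x)$ and using the Cauchy--Schwarz inequality gives
\begin{equation}\label{dF}
\mathcal A\circ dF=\kappa\,H^{1/2}\,O\,H'^{1/2}
\end{equation}
for a linear map $O$ of operator norm at most $1$.

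Suppose that $F(x)$ lies over $M_{S/2+1}$. The curvature of $\bar g$ is $-1$ within distance $R=S/2-1$ of this point, and nonpositive elsewhere. By the Riccati equation, the sphere about $z$ through $F(x)$ has principal curvatures $\coth\bar d$ if $\bar d\leq R$, and between $\tanh R$ and $\coth R$ otherwise. With $\vartheta=\tanh^2R\to1$, it follows that at $F(x)$
\begin{equation}\label{hess}
\vartheta\,(\bar g-dB_z^2)\leq\Hess B_z\leq\vartheta^{-1}(\bar g-dB_z^2).
\end{equation}

We use the inequality of \cite[Appendix B]{BCG2}: if $n\geq3$ and $H$ is positive definite of trace $1$, then
\begin{equation}\label{alg}
\frac{(\det H)^{1/2}}{\det({\rm Id}-H)}\leq\frac{n^{n/2}}{(n-1)^n},
\end{equation}
with equality only for $H={\rm Id}/n$. By monotonicity the same holds for $\tr H\leq1$. For $n\geq4$ the left side tends to $0$ as $H$ degenerates, so near equality forces $H$ to be near ${\rm Id}/n$. Since $\det H'\leq n^{-n}$, (\ref{dF})--(\ref{alg}) give the following over $M_{S/2+1}$:
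\begin{enumerate}
\item[(i)] $|\Jac F|\leq1+o(1)$, uniformly;
\item[(ii)] at points where $\Jac F\to1$, we have $H\to{\rm Id}/n$, $H'\to{\rm Id}/n$ and $|\det O|\to1$, so $dF$ approaches the set of orientation preserving isometries.
\end{enumerate}

\emph{Step 2: base points.} Let $J_l=\Jac F$ on $F^{-1}(M_{S/2})$, and $J_l=0$ elsewhere. As $F$ has degree one, $\int J_l=\Vol(M_{S/2})\to V$. By (i) and the volume assumption, $\int_{Y_l}|1-J_l|\to0$.

The Bishop--Gromov inequality holds on orbifolds \cite{Bo}. With Fubini's theorem, it shows that for each fixed $r$ the average of $|1-J_l|$ over $B(x,r)$ tends to $0$ in $L^1$ as a function of $x$. By (i), the volume of $F^{-1}(M_0)$ is bounded below. A diagonal argument therefore gives $x_l\in F^{-1}(M_0)$ such that
\begin{equation}\label{average}
\frac1{\Vol B(x_l,r)}\int_{B(x_l,r)}|1-J_l|\longrightarrow0\quad\text{for every }r>0.
\end{equation}

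\emph{Step 3: a Lipschitz bound.} This step follows \cite[\S7]{BCG2}. If $H\leq\frac12$ and $F(x)\in M_{S/2+1}$, then (\ref{dF}) and (\ref{hess}) give $\|dF\|\leq2n$ for large $l$. The covariant derivative of $H$ is then bounded by $C$, because $\Hess B_z$ and the logarithmic derivative of $\mu_x$ are bounded. So there is $r_0>0$ such that, if $H(x)\leq\frac13$ and $F(x)\in M_{S/2}$, the two weaker conditions persist on $B(x,r_0)$.

By (ii), (\ref{average}) and the Bishop--Gromov inequality, such points $x$ are $r_0/2$-dense in $B(x_l,r)$ for fixed $r$ and large $l$. Thus $\|dF\|\leq2n$ on $B(x_l,r)$, and $F$ maps this ball into $M_{S/2}$. In particular the ball contains no singular point.

\emph{Step 4: no collapse.} Fix $r_1>0$ such that the balls of radius $4nr_1$ centered in $M_0$ are embedded, and put $v_l=\Vol B(x_l,r_1)$. By the coarea formula, some ball $\Omega=B(x_l,r)$ with $r_1/2\leq r\leq r_1$ has perimeter at most $2v_l/r_1$. The function $\deg(F,\Omega,\cdot)$ is integer valued and compactly supported in an embedded ball of $M$. By Stokes' theorem its total variation is at most $C'v_l$. Its integral is $\int_\Omega J_l\geq v_l/C'$, by (\ref{average}). The Sobolev inequality gives
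\[
(v_l/C')^{\frac{n-1}n}\leq\Big(\int|\deg|^{\frac n{n-1}}\Big)^{\frac{n-1}n}\leq C'v_l.
\]
Hence $v_l$ is bounded below.

\emph{Step 5: the limit.} By \cite{CGT} and the Cheeger--Gromov compactness theorem \cite{P}, a subsequence of $(Y_l,g_l,x_l)$ converges in the pointed $C^{1,\alpha}$ sense to a complete oriented manifold $Y_\infty$ of volume at most $V$. We may assume that the maps $F$ converge locally uniformly to a Lipschitz map $F_\infty:Y_\infty\to M$. By (ii) and (\ref{average}), $\|dF_\infty\|\leq1$ almost everywhere. By the weak continuity of Jacobians, $\Jac F_\infty=1$. So $dF_\infty$ is almost everywhere an orientation preserving isometry.

Such a differential equals its cofactor, so the Piola identity says that $F_\infty$ is weakly harmonic. This is Reshetnyak's argument; see \cite{KMS}. By elliptic regularity $F_\infty$ is a $C^2$ local isometry, and hence a covering. Since $\Vol(Y_\infty)\leq V$, it is an isometry.
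\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Take $L$ from Proposition \ref{first}. Suppose that $|\sigma|\geq L$ and that $g$ satisfies $-1\leq K_g\leq b$ and $\Vol(M(\sigma),g)\leq V$. Then there is a $\delta$-chart of depth $T_0$. Repeated use of Proposition \ref{extend} gives $\delta$-charts of depth $T_0+i\rho$ for every $i\geq 0$. A $\delta$-chart of depth $T$ forces the diameter to be at least $T/2$. This contradicts the compactness of $M(\sigma)$. \qed

\section{Concluding proofs}
The rigidity and convergence statements follow from the same two propositions. For the minimal volume we also need a sequence of metrics whose volumes approach the bound.

\begin{proof}[Proof of Theorem \ref{T2}]
Take $\delta$ and $T_0$ from Proposition \ref{extend}, and suppose that $\Vol(N,g)\leq V$. Then $N$ has $\delta$-charts of depths $T_l\to\infty$. Let $\psi_l$ be the embeddings of Lemma \ref{gauge}. By Lemma \ref{volume}, $\psi_l^*g\to g_0$ in $L^2$ on compact sets, and by (\ref{hbounds}) also in $C^1$. Thus for a fixed point $o\in M$, the pointed spaces $(N,g,\psi_l(o))$ converge to $(M,g_0,o)$.

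The unit balls about $\psi_l(o)$ have volume bounded below, and $N$ has finite volume. So these points stay in a compact set. Passing to a limit point shows that $(N,g)$ is isometric to $(M,g_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
For large $l$, Proposition \ref{first} gives a $\delta$-chart of depth $T_0$ for $g_l$. Proposition \ref{extend} increases the depth $T$ as long as $e^{-(n-1)T}\geq\Vol(M(\sigma),g_l)-V$. So there are $\delta$-charts of depths $T_l\to\infty$. The right side of (\ref{vol}) tends to zero. As in the previous proof, $\psi_l^*g_l\to g_0$ in $C^1$ on compact sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
By Theorem \ref{T1} it remains to bound the infimum from above. This can be done for every $\sigma$, by a collapse of the kind introduced in \cite{G,CG}. Fix $\eta>0$. Fix also a rotationally symmetric disc $D^2$ with $0\leq K\leq b$ which is a cylinder near its boundary, and let $\ell$ be the length of the boundary. To the $j$-th boundary torus of $M_T$ we attach three pieces in turn.

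The first is a warped product $dt^2+f^2|dx|^2$ of length $2/\eta$. Here $f'=-\lambda f$, and $\lambda$ decreases smoothly from $1$ to $0$, is constant near both ends, and satisfies $|\lambda'|\leq\eta$. The sectional curvatures lie between $-\lambda^2+\lambda'$ and $-\lambda^2$, hence in $[-1-\eta,0]$. This piece ends in a cylinder over a flat torus whose volume is a constant multiple of $e^{-(n-1)T}$.

The second piece is $dt^2+G(t)$, where $G(t)$ is a path of flat metrics of constant volume on the torus. It ends at the product of a circle of length $\ell/k_j$, in the class $\sigma_j'$, with a multiple of a fixed flat metric on a complementary subtorus. The two ends are at distance $O(T)$ in $SL(n-1,\R)/SO(n-1)$. Traverse the geodesic between them, starting and ending at rest, with speed and acceleration below a small fixed constant. Then $|K|\leq\min(1,b)$, and the piece has length $O(T)$.

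The third piece is the product of $D^2/\Z_{k_j}$ with that subtorus.

The result is a metric on $M(\sigma)$ with $-1-\eta\leq K\leq b$ and volume at most $V+O(Te^{-(n-1)T})$. Multiply it by $1+\eta$, so that $-1\leq K\leq b$. Letting $T\to\infty$ and then $\eta\to0$ shows that the infimum is at most $V$.

For even $n$, the Gauss--Bonnet formula in finite volume gives $V=\frac12|\chi(M)|\Vol(S^n)$; see \cite{G}. Since tori have zero Euler characteristic, $\chi(M)=\chi(M(\sigma))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $M=S^4\setminus\bigcup_j\Sigma_j$. Then $\chi(M)=2$, so $V=\Vol(S^4)=8\pi^2/3$. If $\sigma_j'$ is the meridian of $\Sigma_j$, then $(S^4,D)$ is the filling with $\sigma_j=k_j\sigma_j'$, and $|\sigma|\to\infty$ as $\min_jk_j\to\infty$. The homology spheres of \cite{RT} are fillings of the same manifold. Theorem \ref{T4} applies in both cases.
\end{proof}

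\end{document}
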